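\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbf A}
\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\Orb}{\mathbf O}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\cfk}{\mathfrak c}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\slf}{\mathfrak{sl}}
\newcommand{\spf}{\mathfrak{sp}}
\newcommand{\V}{\mathrm V}
\newcommand{\W}{\mathrm W}
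\newcommand{\D}{\mathcal D}
\newcommand{\Hgy}{\mathrm H}
\newcommand{\Cpx}{\mathrm C}
\newcommand{\Weyl}{\mathrm{Weyl}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\title{Decomposition theorems for affine W-algebras in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a simple Lie algebra, $f$ a nilpotent element and $k$ any level. A grading of $\g$ that makes $\W^k(\g,f)$ non-negatively graded determines a second nilpotent element $f'$. We prove that a finite \'etale extension of a localisation of $\W^k(\g,f)$ is the tensor product of $\W^k(\g,f')$ with free fields.

This gives a non-trivial inverse Hamiltonian reduction for every $f$ that is not distinguished. It covers all pairs of comparable orbits in type A, and the minimal orbit in every type. In these two cases localisations suffice.

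We also determine which W-algebras decompose with the principal W-algebra as a factor. It follows that the universal affine vertex algebra decomposes along every nilpotent orbit if and only if $\g$ is of type A.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Decomposition theorems and inverse reductions}

Let $\W^k(\g,f)$ be the affine W-algebra of a simple Lie algebra $\g$ and a nilpotent element $f$ at level $k\in\C$ \cite{KRW,KW}. For $f=0$, it is the universal affine vertex algebra $\V^k(\g)$. If the orbit $\Orb_f$ lies in the closure of $\Orb_{f'}$, an \emph{inverse Hamiltonian reduction} is an embedding
\[ \W^k(\g,f)\hookrightarrow P\otimes \W^k(\g,f'), \]
where $P$ is an algebra of chiral differential operators on a variety of dimension $\frac12(\dim\Orb_{f'}-\dim\Orb_f)$. Usually $P$ is built from Weyl vertex algebras $\Weyl_s$ and copies of $\Pi=\Weyl_1[\gamma^{-1}]$.

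A \emph{decomposition theorem} is stronger: it identifies the whole tensor product with a localisation of $\W^k(\g,f)$, or with a finite \'etale extension of one. The model is Losev's theorem for completed enveloping algebras \cite{Los}, which holds for every nilpotent element. Juillard \cite{Jui} recently proved a chiral version for $\g=\slf_N$, $f=0$ and $f'$ minimal, at every level. We study how far it extends.

\subsection{Earlier results}

Inverse reduction goes back to Semikhatov \cite{Sem} and Adamovi\'c \cite{Ada}. Fehily \cite{Feh} obtained it for hook-type orbits in type A. For general orbits in type A, there are two approaches, both at generic level. Butson and Nair \cite{BN} localise sheaves of $\hbar$-adic vertex algebras and use deformation theory. Fasquel and Nakatsuka \cite{FN2} use screening operators and a criterion on pairs of even good gradings. In other types, known families include the subregular orbit in type B \cite{FN1} and the Virasoro-type reductions of \cite{FKN}.

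Decomposition theorems for hook-type orbits are announced in \cite{Jui}, where the minimal orbit outside type A is left for future work. The latter case is settled for \emph{finite} W-algebras by Liu \cite{Liu}.

\subsection{Our contribution}

Let $x\in\g$ be semisimple with rational eigenvalues. Write $\g=\bigoplus_j\g_j$ for its eigenspace decomposition and $G_0$ for its centraliser in the adjoint group. We say that $x$ is \emph{weakly good} for $f$ if
\[ f\in\g_{-1}\quad\text{and}\quad \g^f\subseteq\g_{\leqslant1}. \]
The grading of $\W^k(\g,f)$ defined by $x$ is then non-negative. Its degree $0$ part is a polynomial ring in $m=\dim\g^f_1$ variables. For $Y$ \'etale over $\A^m$, denote by $\W^k(\g,f)_Y$ the base change to $Y$, and by $\D(Y)$ the chiral differential operators on $Y$ (Subsection~\ref{sub:etale}).

\begin{main}[Theorem~\ref{thm:main}]\label{A}
Let $x$ be weakly good for $f$, and let $f'$ be in the open $G_0$-orbit of $\g_{-1}$. For every $k\in\C$, there is a finite \'etale cover $Y$ of a non-empty open subset of $\A^m$ such that
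\[ \W^k(\g,f)\hookrightarrow \W^k(\g,f)_Y\cong \D(Y)\otimes\Weyl_s\otimes\W^k(\g,f'), \]
where $m+s=\frac12(\dim\Orb_{f'}-\dim\Orb_f)$. If $m=1$, one can take $Y=\Gm$, and then $\D(Y)\cong\Pi$.
\end{main}

No assumption is made on the type, the level or the parity of the grading.

\begin{main}[Section~\ref{sec:examples}]\label{B}
The following statements hold for every $k\in\C$.
\begin{enumerate}
\item Let $\g=\slf_N$ and $\Orb_f\subseteq\overline{\Orb_{f'}}$. An iterated localisation of $\W^k(\g,f)$ is isomorphic to $\Pi^{\otimes a}\otimes\Weyl_b\otimes\W^k(\g,f')$, where $a+b=\frac12(\dim\Orb_{f'}-\dim\Orb_f)$.
\item For any $\g$, with highest root $\theta$ and dual Coxeter number $h^\vee$,
\[ \V^k(\g)[e_\theta^{-1}]\cong\Pi\otimes\Weyl_{h^\vee-2}\otimes\W^k(\g,f_\theta). \]
\item For any $\g$ and any non-distinguished $f$, there is an inverse reduction from $\W^k(\g,f)$ to $\W^k(\g,f')$ for some distinguished $f'$.
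\item For $\so_5$ and $\so_7$, inverse reduction holds for all pairs of comparable orbits.
\end{enumerate}
\end{main}

The decomposition of \cite{Jui} is the type A case of (2). An \'etale cover was expected there in the other types, but none is needed.

One would like a decomposition theorem for every nilpotent element in every type, as in \cite{Los}. This is false, even with a generous definition. Denote by $R_V$ the $C_2$-algebra of a vertex algebra $V$. Recall that $\Spec R_{\W^k(\g,f)}$ is the Slodowy slice $S_f$.

\begin{definition*}
The algebra $\W^k(\g,f)$ \emph{decomposes along} $f'$ if there are a vertex algebra $P$ and a homomorphism $\W^k(\g,f)\to P\otimes\W^k(\g,f')$ such that the induced morphism $\Spec R_P\times S_{f'}\to S_f$ is a finite \'etale cover of a non-empty open subset.
\end{definition*}

The factor $P$ is arbitrary. Theorem~\ref{A} and parts (1) and (2) of Theorem~\ref{B} are decompositions in this sense (Corollary~\ref{cor:poisson}).

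\begin{main}[Theorem~\ref{thm:obstruction}]\label{C}
Let $k\in\C$ and let $f$ be non-principal. Then $\W^k(\g,f)$ decomposes along the principal nilpotent element if and only if either $\g$ is of type $\mathrm A$, or $\g$ is of type $\mathrm B$ and $f$ is subregular.

In particular, $\V^k(\g)$ decomposes along every nilpotent element if and only if $\g$ is of type $\mathrm A$.
\end{main}

To prove Theorem~\ref{A}, we write $\W^k(\g,f)$, up to a Weyl factor, as a BRST reduction whose character varies over an affine space. Over $Y$, a gauge transformation makes the character constant. The comparisons of complexes are explicit conjugations, which is why the level plays no role.

Several ideas are borrowed. Moving the grading along a segment and exchanging roots at its critical points comes from the theory of Whittaker models \cite{GGS}; see also \cite{BG}. Comparisons of BRST complexes for good gradings are in \cite{AKM,GJ}. Splitting off free fields is due to Goddard and Schwimmer \cite{GS}. The proof of Theorem~\ref{C} uses permutation representations of the Weyl group, in the spirit of the obstructions to the Gelfand--Kirillov conjecture \cite{CKPR,Pre}.

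\subsection{The $\so_5$ example}

The nilpotent orbits of $\so_5$ form a chain
\[ (1^5)<(2,2,1)<(3,1,1)<(5) \]
of dimensions $0$, $4$, $6$ and $8$. Theorem~\ref{A} applies to each step with $m=1$. Composing the three embeddings gives
\[ \V^k(\so_5)\hookrightarrow\Pi^{\otimes3}\otimes\Weyl_1\otimes\W^k(\so_5,f_{\mathrm{prin}}). \]
The induced Poisson morphism is \'etale. By Theorem~\ref{C}, it is not finite over its image. Thus an inverse reduction can exist when no decomposition does.

\subsection{What remains open}

We classify the decomposable pairs $(f,f')$ only when $\g$ is of type A or $f'$ is principal. Theorem~\ref{C} excludes any chain of decompositions from a non-principal orbit to the principal one in types $\mathrm C_r$ ($r\geqslant3$), D, E, F and G. It does not exclude a mere embedding, and we do not decide whether one exists there. For $m>1$, we do not claim that $Y$ is a product of a torus and an affine space.

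\subsection{Organisation of the paper}

Section~\ref{sec:geometry} contains the geometric input. Section~\ref{sec:free} constructs gauge transformations and proves a cancellation lemma for Weyl factors. These are applied to BRST complexes in Section~\ref{sec:brst}. Theorems~\ref{A}, \ref{B} and \ref{C} are proved in Sections~\ref{sec:main}, \ref{sec:examples} and \ref{sec:obstruction}.

\subsection{Notations and conventions}

We work over $\C$. The adjoint group of $\g$ is $G$, and the normalised invariant form $(\cdot|\cdot)$ identifies $\g$ with $\g^\vee$. For an $\slf_2$-triple $(e,h,f)$, possibly zero, $S_f=f+\g^e$.

Vertex algebra gradings $V=\bigoplus V(\Delta)$ are indexed by $\frac1N\mathbf Z$ for some $N$, and satisfy $V(\Delta)_{(n)}V(\Delta')\subseteq V(\Delta+\Delta'-n-1)$. Juxtaposition is the normally ordered product. Two elements \emph{commute} if their $\lambda$-bracket is zero.

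\section{The geometric setting}\label{sec:geometry}

\subsection{Weakly good gradings}\label{sub:good}

Let $x$ be weakly good for $f$. Choose an $\slf_2$-triple $(e,h,f)$ with $e\in\g_1$ and $h\in\g_0$ \cite{Vin}. The element $Z=x-h/2$ is semisimple, has rational eigenvalues and commutes with the triple. Fix a maximal torus $T$ of the centraliser of the triple whose Lie algebra contains $Z$. By \emph{weight} we mean $T$-weight, and by \emph{charge} we mean $Z$-eigenvalue.

Put $\chi=(f|\cdot)$. We have $\g=[e,\g]\oplus\g^f$. The form $\chi([\cdot,\cdot])$ is non-degenerate on $[e,\g]$ and pairs the $x$-eigenvalues $j$ and $1-j$. Set
\[ \m=[e,\g]\cap\g_{\geqslant1},\qquad U=[e,\g]\cap\bigoplus_{0<j<1}\g_j,\qquad E=f+\g^e_{-1}. \]
Then $U$ is symplectic, and
\begin{equation}\label{eq:dim}
\g_{\geqslant1}=\m\oplus\g_1^f,\qquad \dim\Orb_f=2\dim\m+\dim U.
\end{equation}
Since $\g^e=[e,\g]^\perp$, the space $E$ consists of the linear forms on $\g_{\geqslant1}$ that agree with $\chi$ on $\m$. They are all characters.

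A basis $u_1,\dots,u_m$ of weight vectors of $\g_1^f$ gives coordinates $\gamma_i=(u_i|\cdot)$ on $E$, which vanish at $f$. Each $u_i$ has charge at least $1$, because $h$ has non-positive eigenvalues on $\g^f$.

\subsection{A local section}

The group $G_0$ has finitely many orbits on $\g_{-1}$ \cite{Vin}, so one of them is open.

\begin{lemma}\label{lem:generic}
The open orbit meets $E$. Every $f'$ in this orbit satisfies $\g^{f'}\subseteq\g_{<1}$.
\end{lemma}

\begin{proof}
Since $\g_{-1}=[\g_0,f]\oplus\g^e_{-1}$, the action map $G_0\times E\to\g_{-1}$ is dominant. For $j>1$, the map $\ad f$ is injective on $\g_j$. This is an open condition, so $\ad f'$ is injective on $\g_j$ too. For $j=1$, injectivity is dual to the equality $[\g_0,f']=\g_{-1}$.
\end{proof}

Let $Y$ be an affine variety. A morphism $Y\to G_0$ is \emph{elementary} if it is a finite product of morphisms of two kinds:
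\begin{itemize}
\item $\exp(\phi v)$, with $v\in\g_0$ nilpotent and $\phi\in\C[Y]$;
\item $\phi^\nu$, with $\nu$ a cocharacter of $G_0$ and $\phi\in\C[Y]^\times$.
\end{itemize}

\begin{lemma}\label{lem:section}
Let $f'\in E$ be in the open orbit. There are a connected affine variety $Y$, an \'etale morphism $\xi\colon Y\to E$ and an elementary morphism $g\colon Y\to G_0$ such that $\xi=g\cdot f'$.

If $m=1$, there is a cocharacter $\nu$ of $T$ acting on $\g^e_{-1}$ with weight $n\neq0$. For any such $\nu$, one can take $Y=\Spec\C[u^{\pm1}]$, $g=u^\nu$ and $\xi=f+u^n(f'-f)$.
\end{lemma}

\begin{proof}
Let $G_0^\circ$ be a big Bruhat cell containing $1$. The orbit map $G_0^\circ\to\g_{-1}$ of $f'$ is smooth and its image meets $E$. Its base change to $E$ therefore has a section over some connected affine \'etale $Y\to E$. Every morphism to $G_0^\circ$ is elementary.

If $m=1$, then $f'\neq f$ by Lemma~\ref{lem:generic}, and a suitable multiple of $Z$ provides $\nu$. The last assertion is immediate.
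\end{proof}

\section{Free fields, localisation and gauge transformations}\label{sec:free}

\subsection{Weyl pairs}

For a symplectic space $(U,\omega)$, let $\Weyl(U)$ be the vertex algebra generated by $U$ with $[a_\lambda b]=\omega(a,b)$. We write $\Weyl_s$ when $\dim U=2s$. A \emph{Weyl pair} is a pair of even elements with $[\beta_\lambda\gamma]=1$ and $[\beta_\lambda\beta]=[\gamma_\lambda\gamma]=0$.

\begin{lemma}\label{lem:split}
Let $A$ be non-negatively graded, and let $(\beta,\gamma)$ be a homogeneous Weyl pair with degrees in $(0,1)$. Then $A=\langle\beta,\gamma\rangle\otimes A^{\beta,\gamma}$, where $A^{\beta,\gamma}$ is the commutant. If two such pairs have a member in common, their commutants are isomorphic, by a graded isomorphism that is the identity on $A(0)$.
\end{lemma}

\begin{proof}
The modes $\beta_{(n)}$ and $\gamma_{(n)}$ with $n\geqslant0$ lower the degree. So $A$ is a sum of Fock modules, which gives the tensor product decomposition. The commutant of $\gamma$ alone is then $A^\gamma=\C[\gamma_{(-n)}]_{n\geqslant1}\otimes A^{\beta,\gamma}$. Hence
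\[ A^{\beta,\gamma}\cong A^\gamma\Big/\sum_{n\geqslant1}\gamma_{(-n)}A^\gamma, \]
and the right-hand side does not depend on $\beta$. The same argument applies with $\beta$ and $\gamma$ exchanged. Finally, $A(0)$ commutes with every element of degree less than $1$.
\end{proof}

\subsection{\'Etale extensions}\label{sub:etale}

Let $W$ be non-negatively graded, with $W(0)=\C[\gamma_1,\dots,\gamma_m]$. Make $W$ a module over this ring by letting $\gamma_i$ act as $\gamma_{i(-1)}$. Let $Y\to\A^m$ be \'etale, with $Y$ affine and connected.

An \emph{extension} $W_Y$ is a graded vertex algebra structure on $\C[Y]\otimes_{W(0)}W$ with two properties. First, $w\mapsto1\otimes w$ is a homomorphism. Second, the field of $\phi\in\C[Y]$ is given by Taylor's formula
\begin{equation}\label{eq:taylor}
\phi(z)=\sum_{\alpha\in\mathbf Z_{\geqslant0}^m}\frac1{\alpha!}\,\frac{\partial^{\alpha}\phi}{\partial\gamma^\alpha}\,\prod_i\big(\gamma_i(z)-\gamma_{i(-1)}\big)^{\alpha_i}.
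\end{equation}
Each coefficient is a finite sum on each vector. The formula has three consequences:
\begin{itemize}
\item multiplication by $\phi$ can be expressed through modes of elements of $\C[Y]$, by inverting the formula;
\item it differs from $\phi_{(-1)}$ by a locally nilpotent operator that commutes with it;
\item this difference takes values in $C_2(W_Y)$.
\end{itemize}
Borisov's localisation $W[F^{-1}]$ is constructed by inverting $F_{(-1)}$; see \cite{Bor} and \cite[Section 3]{ADS}. So if $Y=\{F\neq0\}$, its universal property identifies it with $W_Y$.

Grade $\Weyl_m$ with $\gamma_i$ in degree $0$ and $\beta_i$ in degree $1$. Its extension to $Y$ is the algebra $\D(Y)$ of chiral differential operators \cite[Section 3.1]{MSV}. It is generated by $\C[Y]$ and the commuting elements $\beta_i$, with $[\beta_i{}_\lambda\phi]=\partial\phi/\partial\gamma_i$. Its $C_2$-algebra is $\C[\mathrm T^\vee Y]$. The same construction works with holomorphic functions.

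\begin{lemma}\label{lem:pi}
If $Y=\Spec\C[u^{\pm1}]$ and $\gamma=u^n$ with $n\neq0$, then $\D(Y)\cong\Pi$.
\end{lemma}

\begin{proof}
The element $\beta'=nu^{n-1}\beta$ satisfies $[\beta'_\lambda u]=1$. By homogeneity, $\beta'_{(1)}\beta'=\kappa u^{-2}$ for some $\kappa\in\C$. Then $\beta''=\beta'-\frac\kappa2u^{-2}\partial u$ satisfies $\beta''_{(1)}\beta''=0$, so it commutes with itself by skew-symmetry. Thus $(\beta'',u)$ is a Weyl pair. It defines a surjection $\Pi\to\D(Y)$, which is injective because $\Pi$ is simple.
\end{proof}

\subsection{Gauge transformations}

Let $B$ be a vertex superalgebra that admits a non-negative grading with finite-dimensional pieces. Let $J\in B(1)$ be even, with $[J_\lambda J]=\kappa\lambda$. Suppose that $B$ is generated by a finite-dimensional $J_{(0)}$-stable space $L$, with $J_{(1)}L\subseteq\C$ and $J_{(n)}L=0$ for $n\geqslant2$.

\begin{lemma}\label{lem:gauge}
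Consider either of the following situations:
\begin{enumerate}
\item $J_{(0)}$ is nilpotent on $L$, and $\ell\in\C[Y]$;
\item $J_{(0)}$ is diagonalisable on $L$ with integer eigenvalues, and $\ell=\log\phi$ with $\phi\in\C[Y]^\times$.
\end{enumerate}
Then $\sigma=\exp\big((\ell J)_{(0)}\big)$ defines an automorphism of $\D(Y)\otimes B$. It fixes $\C[Y]$ and every element of $B$ that commutes with $J$. Moreover,
\begin{equation}\label{eq:sigma}
\sigma(\beta_i)=\beta_i-\frac{\partial\ell}{\partial\gamma_i}\Big(J+\frac\kappa2\partial\ell\Big),
\end{equation}
and $\sigma(w)=e^{\ell J_{(0)}}w$ for $w\in L$ with $J_{(1)}w=0$.
\end{lemma}

\begin{proof}
The derivation $D=(\ell J)_{(0)}=\sum_n\ell_{(-n-1)}J_{(n)}$ kills functions. For $w\in L$, it satisfies
\[ Dw=\ell\,J_{(0)}w+\partial\ell\,J_{(1)}w,\qquad D\beta_i=-\frac{\partial\ell}{\partial\gamma_i}J,\qquad DJ=\kappa\,\partial\ell. \]
In case (1), $D$ is nilpotent on each generator, so it is locally nilpotent, and all assertions follow.

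In case (2), choose a small ball $\Omega\subset Y$ on which $\ell$ is holomorphic, and work in $\D(\Omega)\otimes B$. Each graded piece is a free module of finite rank over the holomorphic functions, and $D$ is a linear endomorphism of it. So $\exp(sD)$ is well defined and entire in $s$. The $n$-th products are bidifferential operators. Hence the compatibility of $\exp(sD)$ with these products is an identity between holomorphic functions on $\Omega\times\C$. It holds as a power series in $s$, so it holds for all $s$.

At $s=1$ we obtain \eqref{eq:sigma}, and $\sigma(w)=\phi^qw+(J_{(1)}w)\,\phi^{-1}\partial\phi$ when $J_{(0)}w=qw$. The formulas for $s=-1$ are similar. They involve only regular functions on $Y$, so $\sigma$ restricts to an automorphism of $\D(Y)\otimes B$.
\end{proof}

\subsection{Cancellation of Weyl factors}

Consider a graded vertex algebra
\[ A=\D(Y)\otimes\Weyl(U)\otimes B, \]
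where $Y$ may be a point. Assume that $U$ has degrees in $(0,1)$, and that $B$ is non-negatively graded with
\begin{equation}\label{eq:nopairing}
B(0)=\C,\qquad B(j)_{(0)}B(1-j)=0\quad\text{for }0<j<1.
\end{equation}
We also allow the three factors to carry an auxiliary grading by weights, preserved by all products.

\begin{lemma}\label{lem:cancel}
Let $U_1\subset A$ be the span of mutually commuting Weyl pairs, homogeneous for degree and weight, with degrees in $(0,1)$. After shrinking $Y$, the commutant of $U_1$ is isomorphic to $\D(Y)\otimes\Weyl(U_2)\otimes B$, where $U\cong U_1\oplus U_2$ as graded spaces. The isomorphism preserves degrees and weights, and is the identity on $\C[Y]$.

No shrinking is needed if $Y$ is a point, or if $Y=\Spec\C[u^{\pm1}]$ and $u$ has non-zero weight. If $Y$ is a point, then $U\cong U_1\oplus U_2$ also preserves weights.
\end{lemma}

\begin{proof}
By induction, we may assume that $U_1$ is spanned by one pair $(\beta,\gamma)$, of degrees $1-j$ and $j$. The $0$-th product is a $\C[Y]$-bilinear pairing $A(1-j)\times A(j)\to\C[Y]$.

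Over $\C[Y]$, the space $A(j)$ is spanned by $U(j)$, by $B(j)$, and by products of two elements of positive degree. For $a\in A(1-j)$, the derivation $a_{(0)}$ kills every element of degree less than $j$, hence all these products. The same holds with $j$ and $1-j$ exchanged. By \eqref{eq:nopairing}, the pairing only depends on the components in $\C[Y]\otimes U$.

Since $\beta_{(0)}\gamma=1$, there is a homogeneous $\beta_0\in U(1-j)$ such that $\phi=\beta_{0(0)}\gamma$ is non-zero. Shrink $Y$ so that $\phi$ is invertible. In the two special cases, $\phi$ is already invertible because it is homogeneous for weights. If $Y$ is a point, $\beta_0$ has the weight of $\beta$.

Complete $\beta_0$ to a homogeneous Weyl pair $(\beta_0,\gamma_0)$ in $U$, with orthogonal complement $U_2$. Apply Lemma~\ref{lem:gauge}(2) to $\langle\beta_0,\gamma_0\rangle$ and $J=\gamma_0\beta_0$. We get an automorphism $\sigma$ of $A$ with $\sigma(\beta_0)=\phi^{-1}\beta_0$ and $\sigma(\gamma_0)=\phi\gamma_0$. In the sequence of Weyl pairs
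\[ (\beta,\gamma),\qquad(\phi^{-1}\beta_0,\gamma),\qquad(\phi^{-1}\beta_0,\phi\gamma_0), \]
consecutive terms share a member. By Lemma~\ref{lem:split}, their commutants are isomorphic. The last commutant is the image under $\sigma$ of $\D(Y)\otimes\Weyl(U_2)\otimes B$. On this subalgebra, $\sigma$ preserves degrees and weights by \eqref{eq:sigma}.
\end{proof}

\section{Chiral Hamiltonian reduction}\label{sec:brst}

\subsection{BRST complexes}

Let $\n\subset\g$ be a subalgebra consisting of nilpotent elements, with basis $(a_i)$. Let $\mathrm F(\n)$ be generated by odd elements $b(a)$, linear in $a\in\n$, and $c^i$, with $[b(a_i)_\lambda c^j]=\delta_{ij}$. For $v\in\g$ normalising $\n$, define the following elements of $\V^k(\g)\otimes\mathrm F(\n)$:
\[ Q_\n=\sum_ia_ic^i-\frac12\sum_{i,j}c^ic^jb([a_i,a_j]),\qquad \widehat v=v+\sum_ib([v,a_i])c^i. \]
The mode $\widehat v_{(0)}$ acts on the generators by the adjoint and coadjoint representations. One has $[\widehat v_\lambda\widehat v]=\kappa\lambda$ with $\kappa=k(v|v)+\tr_\n((\ad v)^2)$. In particular, $\kappa=0$ if $v$ is nilpotent.

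\begin{lemma}\label{lem:anomaly}
The elements $\widehat v$ and $Q_\n$ commute.
\end{lemma}

\begin{proof}
We have $\widehat v_{(0)}Q_\n=0$ because $Q_\n$ is built from invariant tensors. By Wick's theorem, there is no pole of order greater than $2$, and $\widehat v_{(1)}Q_\n=\sum_i\kappa_ic^i$. Here $\kappa_i$ is a linear combination of $(v|a_i)$, $\tr_\n(\ad v\ad a_i)$ and $\tr_\n\ad[v,a_i]$. By Lie's theorem, the solvable algebra $\C v+\n$ acts on $\g$ and on $\n$ by triangular matrices, and $\n$ acts by strictly triangular ones. So these three numbers vanish.
\end{proof}

Let $P$ be a vertex algebra and $\xi\colon\n\to P$ a linear map with $[\xi(a)_\lambda\xi(a')]=-\xi([a,a'])$. Put $c(\xi)=\sum_i\xi(a_i)c^i$. The BRST complex is
\[ \Cpx(\n,P,\xi)=\V^k(\g)\otimes\mathrm F(\n)\otimes P,\qquad d=(Q_\n-c(\xi))_{(0)}. \]
Its total cohomology is denoted by $\Hgy(\n,P,\xi)$. We omit $P$ when $P=\C$. A morphism from $Y$ to the space of characters of $\n$ gives such a map $\xi$, with $P=\D(Y)$.

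Suppose that $\n$ is stable under $x$ and $T$. For a weight vector $a\in\g_j$, we give $a$, $b(a)$ and $\xi(a)$ the degree $1-j$ and the weight of $a$. The dual ghost has degree $j$ and the opposite weight. Then $d$ preserves degrees and weights.

We recall the definition of the W-algebra. Take the Dynkin grading $x=h/2$ and $P=\Weyl(\g_{1/2})$. Choose a basis of weight vectors $u_i,v_i$ of $\g_{1/2}$ such that $\chi([v_i,u_j])=\delta_{ij}$ and the $u_i$, as well as the $v_i$, span an isotropic subspace. Then
\begin{equation}\label{eq:KRW}
\W^k(\g,f)=\Hgy(\g_{>0},P,\xi),\qquad \xi|_{\g_{\geqslant1}}=\chi,\quad\xi(u_i)=\gamma_i,\quad\xi(v_i)=-\beta_i.
\end{equation}
This is the definition of \cite{KRW} applied to the conjugate element $-f$. We use the following facts, valid for all $k$ \cite{KW,DK,Ara}.
\begin{itemize}
\item The cohomology \eqref{eq:KRW} lies in ghost number $0$. It is freely generated by elements indexed by a homogeneous basis of $\g^f$, with the same degrees and weights.
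\item Its $C_2$-algebra is the Poisson algebra $\C[S_f]$.
\item For any non-negative grading, the associated graded algebra of the increasing Li filtration is the polynomial ring $\C[\mathrm J_\infty S_f]$.
\end{itemize}
Every homogeneous non-scalar element has Dynkin degree at least $1$, so a $0$-th product is never a non-zero scalar. Hence $\W^k(\g,f)$, graded by $x$, satisfies \eqref{eq:nopairing} whenever $\g^f\subseteq\g_{<1}$.

\subsection{Operations on BRST complexes}

\begin{lemma}\label{lem:move}
Let $\xi$ be a morphism from $Y$ to the characters of $\n$. Let $g=\exp(\phi v)$ with $v$ nilpotent, or $g=\phi^\nu$, where $v$ or $\nu$ normalises $\n$. Then there is an isomorphism of differential vertex superalgebras
\[ \Cpx(\n,\D(Y),\xi)\cong\Cpx(\n,\D(Y),g\cdot\xi) \]
that is the identity on $\C[Y]$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:gauge} to $B=\V^k(\g)\otimes\mathrm F(\n)$, with $J=\widehat v$ or $J=\widehat\nu$. The required grading of $B$ is the one with $\g$ and $b(\n)$ in degree $1$ and the $c^i$ in degree $0$. The automorphism $\sigma$ fixes $Q_\n$ by Lemma~\ref{lem:anomaly}, and sends $c(\xi)$ to $c(g\cdot\xi)$.
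\end{proof}

\begin{lemma}\label{lem:remove}
Let $\n=\n'\oplus\C v$ with $\n'$ an ideal, and let $P=P'\otimes\langle\beta,\gamma\rangle$ for a Weyl pair $(\beta,\gamma)$. Suppose that $\xi(v)=-\beta$ and $\xi|_{\n'}=\xi'\circ e^{\gamma\ad v}$, where $\xi'\colon\n'\to P'$. Then
\[ \Hgy(\n,P,\xi)\cong\Hgy(\n',P',\xi'). \]
\end{lemma}

\begin{proof}
Let $c^v$ be the ghost dual to $v$, and form $\widehat v$ with respect to $\n'$. Then
\[ Q_\n-c(\xi)=Q_{\n'}-c(\xi|_{\n'})+c^v(\widehat v+\beta). \]
The automorphism $\exp((\gamma\widehat v)_{(0)})$ fixes $Q_{\n'}$, $c^v$ and $\widehat v$. It sends $\beta$ to $\beta-\widehat v$ and $c(\xi|_{\n'})$ to $c(\xi')$. So it transforms the element above into $Q_{\n'}-c(\xi')+c^v\beta$.

The complex thus becomes the tensor product of $\Cpx(\n',P',\xi')$ with $\langle\beta,\gamma,b(v),c^v\rangle$, whose differential is $(c^v\beta)_{(0)}$. The second factor is a Koszul complex with cohomology $\C$.
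\end{proof}

\begin{lemma}\label{lem:relax}
Let $[\n,\n]\subseteq\n'\subseteq\n$ and let $\chi$ be a character of $\n$. Let $u_1,\dots,u_m\in\ker\chi$ be a basis of a complement of $\n'$. Define $\xi$ by $\xi|_{\n'}=\chi$ and $\xi(u_i)=\gamma_i$. Then
\[ \Hgy(\n,\D(\A^m),\xi)\cong\Hgy(\n',\chi). \]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:remove} successively, with $v=u_i$ and the Weyl pair $(-\gamma_i,\beta_i)$. Its hypothesis holds because $\xi$ vanishes on $[\n,\n]$.
\end{proof}

\begin{lemma}[Root exchange]\label{lem:exchange}
Let $\n=\n'\oplus\C u$ with $[\n,\n]\subseteq\n'$, and let $\chi$ be a character of $\n$ with $\chi(u)=0$. Suppose that a nilpotent element $v\in\g$ satisfies
\[ [v,\n]\subseteq\n',\qquad\chi([v,\n'])=0,\qquad\chi([v,u])=1. \]
Then $\Hgy(\n',\chi)\cong\Weyl_1\otimes\Hgy(\n,\chi)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:relax}, $\Hgy(\n',\chi)\cong\Hgy(\n,\D(\A^1),\xi)$, where $\xi|_{\n'}=\chi$ and $\xi(u)=\gamma$. The hypotheses say that $\xi=\exp(-\gamma v)\cdot\chi$. By Lemma~\ref{lem:move}, we may replace $\xi$ by the constant character $\chi$. The factor $\D(\A^1)=\Weyl_1$ then splits off.
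\end{proof}

For homogeneous data, the conjugations in Lemmas~\ref{lem:remove}--\ref{lem:exchange} are exponentials of zero modes of elements of degree $1$ and weight $0$. So these isomorphisms preserve degrees and weights. In Lemma~\ref{lem:exchange}, the generators $\gamma$ and $\beta$ have the degrees and weights of $u$ and $v$.

\subsection{The W-algebra from a weakly good grading}

We use the notation of Subsection~\ref{sub:good}. An element of $U\cap\g_j$ has degree $1-j$ in $\Weyl(U)$.

\begin{proposition}\label{prop:compare}
If $x$ is weakly good for $f$, there is an isomorphism
\[ \Hgy(\m,\chi)\cong\Weyl(U)\otimes\W^k(\g,f) \]
that preserves degrees and weights.
\end{proposition}

\begin{proof}
For rational $t\in[0,1]$, let $x_t=h/2+tZ$, with eigenspaces $\g^t_j$. Since $\g^f\subseteq\g^0_{\leqslant0}\cap\g^1_{\leqslant1}$, we have $\g^f\subseteq\g^t_{\leqslant t}$. So $x_t$ is weakly good. Let $\m_t$ and $U_t$ be the corresponding spaces, and let $(*_t)$ be the statement for $x_t$.

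The degree for one value of $t$ and the weight determine the degree for all $t$. The spaces $\m_t$ and $U_t$ are locally constant outside a finite set of rational values. It therefore suffices to prove $(*_0)$ and, for small $\varepsilon>0$, the implications $(*_{t-\varepsilon})\Rightarrow(*_t)$ and $(*_t)\Rightarrow(*_{t+\varepsilon})$.

\emph{The case $t=0$.} Here $\m_0=\g^0_{\geqslant1}$ and $U_0=\g^0_{1/2}$. In \eqref{eq:KRW}, remove the $v_i$ one at a time by Lemma~\ref{lem:remove}. At the step for $v_i$, the map $\xi'$ is the restriction of $\xi$, modified by $\xi'(u_i)=0$. This gives
\[ \W^k(\g,f)\cong\Hgy\Big(\m_0\oplus\bigoplus_i\C u_i,\chi\Big). \]
Now add the $u_i$ to $\m_0$ one at a time, applying Lemma~\ref{lem:exchange} with $v=v_i$. This proves $(*_0)$.

\emph{From $t-\varepsilon$ to $t$.} Let $q$ denote the charge. Since $\g^f\cap\g^t_1$ has positive charges,
\[ \m_{t-\varepsilon}=\g^t_{>1}\oplus(\g^t_1)_{q\leqslant0}. \]
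Put $I=[e,\g]\cap(\g^t_1)_{q>0}$ and $I'=[e,\g]\cap(\g^t_0)_{q<0}$. These spaces are dual for $\chi([\cdot,\cdot])$, and
\[ \m_t=\m_{t-\varepsilon}\oplus I,\qquad U_{t-\varepsilon}=U_t\oplus I\oplus I'. \]
Choose a basis $u_1,u_2,\dots$ of weight vectors of $I$, ordered by increasing charge. Let $v_i\in I'$ satisfy $\chi([v_i,u_j])=\delta_{ij}$, and put $\n_i=\m_{t-\varepsilon}\oplus\C u_1\oplus\dots\oplus\C u_i$.

We check the hypotheses of Lemma~\ref{lem:exchange}. We have $[\n_i,\n_i]\subseteq\g^t_{\geqslant2}\subseteq\n_{i-1}$. The element $v_i$ is nilpotent because its charge is non-zero. The ordering gives $[v_i,\n_i]\subseteq\m_{t-\varepsilon}$. Finally, $\chi([v_i,\n_{i-1}])=0$: this holds on $\g^t_{>1}$ by degree, on $(\g^t_1)_{q\leqslant0}$ by charge, and on the $u_j$ with $j<i$ by duality. Therefore
\begin{equation}\label{eq:cross}
\Hgy(\m_{t-\varepsilon},\chi)\cong\Weyl(I\oplus I')\otimes\Hgy(\m_t,\chi).
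\end{equation}

Grade both sides by $x_{t-\varepsilon}$. By $(*_{t-\varepsilon})$, the left-hand side is $\Weyl(U_{t-\varepsilon})\otimes\W^k(\g,f)$. The W-algebra satisfies \eqref{eq:nopairing} because $t-\varepsilon<1$, and $I\oplus I'$ has degrees in $(0,1)$. By Lemma~\ref{lem:cancel} with $Y$ a point, the commutant of $I\oplus I'$ is $\Weyl(U_t)\otimes\W^k(\g,f)$. This proves $(*_t)$.

\emph{From $t$ to $t+\varepsilon$.} Here $t<1$, so $\g^f\cap\g^t_1=0$. The proof of \eqref{eq:cross} applies with the signs of the charges reversed. It gives $\Hgy(\m_{t+\varepsilon},\chi)\cong\Weyl(I\oplus I')\otimes\Hgy(\m_t,\chi)$, where now $U_{t+\varepsilon}=U_t\oplus I\oplus I'$. So $(*_t)$ implies $(*_{t+\varepsilon})$.
\end{proof}

\section{Decomposition theorem in the chiral setting}\label{sec:main}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $x$ be weakly good for $f$, let $f'$ be in the open $G_0$-orbit of $\g_{-1}$, and let $k\in\C$. Grade $W=\W^k(\g,f)$ and $W'=\W^k(\g,f')$ by $x$. Then $W(0)\cong\C[E]$. There are a connected finite \'etale cover $Y$ of a principal open subset of $E$, an extension $W_Y$ and a graded isomorphism
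\[ W_Y\cong\D(Y)\otimes\Weyl_s\otimes W',\qquad m+s=\tfrac12(\dim\Orb_{f'}-\dim\Orb_f). \]
The homomorphism $W\to W_Y$ is injective.

If $m=1$, one can take $Y=\Gm$, and then $\D(Y)\cong\Pi$. If moreover a cocharacter of $T$ acts on $\g^e_{-1}$ with weight $1$, one can take $W_Y=W[\gamma_1^{-1}]$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:generic}, we may assume $f'\in E$. Choose $Y$, $\xi$ and $g$ as in Lemma~\ref{lem:section}. We also write $\xi$ for the tautological family of characters of $\g_{\geqslant1}$ over $E$. Put
\[ A=\Hgy(\g_{\geqslant1},\D(E),\xi),\qquad A_Y=\Hgy(\g_{\geqslant1},\D(Y),\xi). \]
By Lemma~\ref{lem:relax} and Proposition~\ref{prop:compare},
\begin{equation}\label{eq:left}
A\cong\Hgy(\m,\chi)\cong\Weyl(U)\otimes W.
\end{equation}
The differential contains no mode of the $\beta_i$, so it is linear over $\C[Y]$. As $Y\to E$ is flat,
\begin{equation}\label{eq:flat}
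A_Y=\C[Y]\otimes_{\C[E]}A.
\end{equation}
Formula \eqref{eq:taylor} holds on the complex, hence on $A_Y$.

Let $\chi'=(f'|\cdot)$. The group $G_0$ normalises $\g_{\geqslant1}$, and $\xi=g\cdot\chi'$. Applying Lemma~\ref{lem:move} to each factor of $g$ gives a graded isomorphism $A_Y\cong\D(Y)\otimes\Hgy(\g_{\geqslant1},\chi')$. By Lemma~\ref{lem:generic}, $x$ is weakly good for $f'$, and the spaces attached to $f'$ in Subsection~\ref{sub:good} are $\m'=\g_{\geqslant1}$ and some $U'$. Proposition~\ref{prop:compare} then gives
\begin{equation}\label{eq:right}
A_Y\cong\D(Y)\otimes\Weyl(U')\otimes W'.
\end{equation}
This isomorphism is the identity on $\C[Y]$.

In particular, the natural map $\C[E]\to A(0)=W(0)$ is injective. Both sides are polynomial rings whose generators have the charges of $\g_1^f$. These charges are positive, so the charge spaces on both sides have the same finite dimension. Hence $\C[E]\cong W(0)$.

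The elements of $U$ have degree less than $1$, so they commute with $\C[Y]$. Their modes are therefore $\C[Y]$-linear. By \eqref{eq:left} and \eqref{eq:flat}, the commutant of $U$ in $A_Y$ is $\C[Y]\otimes_{\C[E]}W$. This defines the extension $W_Y$.

Since $\g^{f'}\subseteq\g_{<1}$, the algebra $W'$ satisfies \eqref{eq:nopairing}. We apply Lemma~\ref{lem:cancel} to \eqref{eq:right}, with $U_1=U$. After shrinking $Y$,
\[ W_Y\cong\D(Y)\otimes\Weyl_s\otimes W',\qquad 2s=\dim U'-\dim U. \]
The formula for $m+s$ follows from \eqref{eq:dim}. The isomorphism is the identity on $\C[Y]$, so we may localise further and make $Y$ finite over a principal open subset of $E$.

A non-zero element of $\C[E]$ acts on the associated graded algebra $\C[\mathrm J_\infty S_f]$ of $W$ as multiplication by a non-zero polynomial. So $W$ is torsion-free over $\C[E]$, and $W\to W_Y$ is injective.

Suppose now that $m=1$, and take $g=u^\nu$ as in Lemma~\ref{lem:section}. Grade the complex by $\nu$-weights, giving $u$ the weight $-1$. The differential preserves this grading. The gauge transformation multiplies a generator of $\V^k(\g)\otimes\mathrm F(\g_{\geqslant1})$ of weight $p\neq0$ by $u^p$. It preserves the weights of the remaining generators. So under \eqref{eq:right}, the $\nu$-grading is carried by $\D(Y)$ alone.

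The Weyl pairs of $U$ can be chosen homogeneous, so Lemma~\ref{lem:cancel} requires no shrinking. Lemma~\ref{lem:pi} gives $\D(Y)\cong\Pi$. If $n=1$, then $Y=E\setminus\{f\}$ and $W_Y=W[\gamma_1^{-1}]$.
\end{proof}

\subsection{The Poisson version}

The inclusion $W(0)\to R_W$ defines a morphism $S_f\to E$.

\begin{corollary}\label{cor:poisson}
There are isomorphisms
\[ S_f\times_EY\cong\Spec R_{W_Y}\cong\mathrm T^\vee Y\times\C^{2s}\times S_{f'}. \]
In particular, $\W^k(\g,f)$ decomposes along $f'$.
\end{corollary}

\begin{proof}
The second isomorphism follows from Theorem~\ref{thm:main}. By the consequences of \eqref{eq:taylor}, the natural homomorphism $\C[Y]\otimes_{\C[E]}R_W\to R_{W_Y}$ is surjective. Its source is a polynomial ring over $\C[Y]$, because $W$ is freely generated. Source and target are domains of dimension $\dim S_f$, so the map is an isomorphism.
\end{proof}

\section{Examples of decompositions}\label{sec:examples}

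We use the following observation to identify $f'$. Let $\mathfrak l\subseteq\g$ be a reductive subalgebra, stable under $\ad x$, on which the invariant form is non-degenerate. Suppose that $f'$ is the sum of $f''\in\mathfrak l$ and an element of $\mathfrak l^\perp$ centralising $\mathfrak l$. Projecting the equality $[\g_0,f']=\g_{-1}$ to $\mathfrak l$ shows that $f''$ is generic in $\mathfrak l_{-1}$.

\subsection{Type A}

\begin{proof}[Proof of Theorem~\ref{B}(1)]
Let $f$ have Jordan type $\lambda$. Write $\C^N=\bigoplus_aV_a$ as a sum of irreducible $\slf_2$-modules of dimensions $\lambda_a$, and let $T$ act by scalars on each $V_a$. Fix $i\neq j$ with $\lambda_i\geqslant\lambda_j$. Define
\[ \rho(a,a)=0,\qquad\rho(a,b)=1+\tfrac12|\lambda_a-\lambda_b|\quad\text{for }a\neq b. \]
This is a metric, and its triangle inequality is strict for three distinct points. Up to a common shift, let $Z$ act on $V_a$ by
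\[ z_a=\tfrac12\big(\rho(a,j)-\rho(a,i)\big). \]
For $a\neq b$, we get $z_a-z_b\leqslant\rho(a,b)$, with equality only for $(a,b)=(i,j)$.

The eigenvalues of $x=h/2+Z$ on $\Hom(V_b,V_a)^f$ are simple, and the largest one is $z_a-z_b-\frac12|\lambda_a-\lambda_b|$. So $x$ is weakly good, $m=1$ and $\g^e_{-1}\subseteq\Hom(V_i,V_j)$. The cocharacter that rescales $V_j$ acts on this line with weight $1$. Theorem~\ref{thm:main} gives
\[ \W^k(\g,f)[\gamma_1^{-1}]\cong\Pi\otimes\Weyl_s\otimes\W^k(\g,f'). \]

Up to a shift, the eigenvalues of $x$ are $1,\dots,\lambda_i$ on $V_i$ and $0,\dots,\lambda_j-1$ on $V_j$. A generic endomorphism of degree $-1$ of $V_i\oplus V_j$ has Jordan type $(\lambda_i+1,\lambda_j-1)$. On the other summands, $f'$ agrees with $f$. So $f'$ is obtained by the move
\[ (\lambda_i,\lambda_j)\longmapsto(\lambda_i+1,\lambda_j-1). \]

These moves generate the dominance order. We iterate, each time regrading and localising the last tensor factor. By Corollary~\ref{cor:poisson}, the resulting morphism to $S_f$ is a composite of open immersions.
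\end{proof}

\subsection{Small orbits in any type}

\begin{proof}[Proof of Theorem~\ref{B}(2)]
Take $f=0$ and $x=\theta^\vee/2$. Then $\g_{\geqslant1}=\C e_\theta$, so $m=1$ and $f'=f_\theta$. Here $T$ is a maximal torus of the adjoint group. Since $\theta$ is conjugate to a simple root, some cocharacter of $T$ acts on $f_\theta$ with weight $1$. We conclude by Theorem~\ref{thm:main} and the equality $\dim\Orb_{f_\theta}=2h^\vee-2$.
\end{proof}

More generally, let $(e',h',f')$ be any triple with $(\ad f')^3=0$. Then $h'/2$ is weakly good for $0$, and $f'$ is generic in $\g_{-1}$. So $\V^k(\g)$ decomposes along $f'$.

\subsection{Non-distinguished orbits}

\begin{proof}[Proof of Theorem~\ref{B}(3)]
As $f$ is not distinguished, some non-zero cocharacter $Z_0$ centralises its triple. It acts non-trivially on $\g^f$, which generates $\g$ under $\ad e$. Its eigenvalues on $\g^f$ are symmetric, because each $\slf_2$-isotypic component of $\g$ is self-dual. So one of them is positive.

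Hence there is a largest $t$ such that $h/2+tZ_0$ is weakly good for $f$. It is rational, and $m\geqslant1$ for this grading. Theorem~\ref{thm:main} gives an inverse reduction to a strictly larger orbit. We iterate until we reach a distinguished orbit. The free fields form the algebra of chiral differential operators on a product of the successive varieties $Y\times\A^s$.
\end{proof}

\subsection{Orthogonal and symplectic algebras}

Call a part $\ell$ of a partition \emph{orthogonal} if it is odd and $\g=\so_N$, or if it is even and $\g=\spf_N$. Call it \emph{symplectic} otherwise.

\begin{proposition}\label{prop:moves}
Theorem~\ref{thm:main} applies with $m=1$ to the following moves:
\begin{enumerate}
\item $(\ell,\ell)\mapsto(\ell+1,\ell-1)$, for $\ell$ symplectic;
\item $(\ell,\ell,\ell,\ell)\mapsto(\ell+1,\ell+1,\ell-1,\ell-1)$, for $\ell$ orthogonal;
\item $(\ell,\ell)\mapsto(\ell+2,\ell-2)$, for $\ell\geqslant2$ orthogonal of multiplicity exactly $2$;
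\item $(2r-1,1,1)\mapsto(2r+1)$ in $\so_{2r+1}$, for $r\geqslant2$.
\end{enumerate}
In \textup{(1)--(3)}, the other parts are arbitrary and remain unchanged.
\end{proposition}

\begin{proof}
Let $M_\ell$ be the irreducible $\slf_2$-module of dimension $\ell$. We identify $\g$ with the exterior or symmetric square of $\C^N$.

In cases (1) and (2), the centraliser of the triple contains $\spf_2$ or $\so_4$, acting on the multiplicity space of $M_\ell$. Let $y$ be a minimal nilpotent element of this subalgebra, and let $Z$ be half of its neutral element. All charges on $\g$ are at most $1$. The space $\g^f_1$ consists of the vectors of charge $1$ centralising the triple, so it is a line. We have $f'=f+y$, and its type follows from $M_\ell\otimes M_2=M_{\ell+1}\oplus M_{\ell-1}$.

In case (3), let $Z$ act by $\pm1$ on two dual isotropic copies of $M_\ell$. The charge $1$ part of $\g$ contains no trivial $\slf_2$-module, since no other part equals $\ell$. The charge $2$ part is $M_3\oplus M_7\oplus\cdots$. So $x$ is weakly good and $m=1$. On the two copies of $M_\ell$, the element $x$ defines the Dynkin grading of $(\ell+2,\ell-2)$, which identifies $f'$.

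In case (4), let $Z$ act by $\pm r$ on the two trivial summands. The positive charge part of $\g$ is $M_{2r-1}$, of charge $r$. So $x$ is weakly good and $m=1$. Moreover, $x$ defines the principal grading.
\end{proof}

Move (4) gives a decomposition underlying the inverse reduction of \cite{FN1}. See \cite{FKN} for inverse reductions related to the other moves.

\begin{proof}[Proof of Theorem~\ref{B}(4)]
The orbits of $\so_5$ and of $\so_7$ are totally ordered:
\begin{gather*}
(1^5)<(2^2,1)<(3,1^2)<(5),\\
(1^7)<(2^2,1^3)<(3,1^4)<(3,2^2)<(3^2,1)<(5,1^2)<(7).
\end{gather*}
The steps are the moves (2), (1), (4) for $\so_5$, and (2), (1), (2), (1), (3), (4) for $\so_7$.
\end{proof}

\section{The obstruction outside type A}\label{sec:obstruction}

\subsection{Recollections on Slodowy slices}

Let $\h$ be a Cartan subalgebra, $r=\dim\h$, and let $\mathsf W$ be the Weyl group. Put $\cfk=\h/\mathsf W$. Let $\pi\colon S_f\to\cfk$ be the adjoint quotient, with fibres $S_p$. Assume that $f$ is not principal, and let $\mathcal B_f$ be its Springer fibre. Cohomology has rational coefficients. We use three known facts.
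\begin{enumerate}
\item[(F1)] The map $\pi$ is flat, with irreducible normal fibres. Their smooth loci are symplectic leaves \cite[Section 3]{LNSS}. So the rational Casimir functions on $S_f$ form the field $\C(\cfk)$.
\item[(F2)] The simultaneous resolution of $\pi$ is topologically trivial \cite[Section 4.2]{Slo}. For $p$ outside the discriminant, it identifies $\Hgy^2(S_p)$ with $\Hgy^2(\mathcal B_f)$, compatibly with restriction from the case $f=0$. In that case, the monodromy is the reflection representation $\h_\Q$ of $\mathsf W$.
\item[(F3)] The restriction $\h_\Q\to\Hgy^2(\mathcal B_f)$ is injective. It is bijective in type B if $f$ is not subregular. The dimension of $\Hgy^2(\mathcal B_f)$ is at most its value for the subregular orbit. This value is $r$ in simply-laced types, and $r+1$, $6$, $4$ in types $\mathrm C_r$, $\mathrm F_4$, $\mathrm G_2$ \cite[Theorem 1.3 and Section 5]{LNSS}.
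\end{enumerate}

\subsection{A decomposition is a constant family}

Let $\Sigma\cong\A^r$ be the principal Slodowy slice. Its Poisson bracket is zero.

\begin{lemma}\label{lem:base}
Let $X$ be a connected affine Poisson scheme, and let $\varphi\colon X\times\Sigma\to S^\circ$ be a finite \'etale Poisson cover of a non-empty open subset $S^\circ\subseteq S_f$. Then $\pi\circ\varphi=\psi\circ\mathrm{pr}_\Sigma$ for an isomorphism $\psi\colon\Sigma\to\cfk$.
\end{lemma}

\begin{proof}
The scheme $X$ is a smooth irreducible variety of dimension $\dim S_f-r$. This is the generic rank of the Poisson structure of $S_f$, so $X$ is generically symplectic. As $\varphi$ is \'etale, the functions on $\cfk$ pull back to Casimir functions. They are therefore constant along $X$. This defines a dominant morphism $\psi$.

For $s\in\Sigma$, the image of $X\times\{s\}$ is dense in $S_{\psi(s)}$. It contains a point where $\pi$ is smooth, so $\psi$ is \'etale at $s$.

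We show that $\psi$ is finite. Let $F\in\C[\Sigma]$, and let $\sum a_iF^i=0$ be its monic minimal equation over $\C(S_f)$. The $a_i$ are regular on $S^\circ$, because $\varphi$ is finite and $S^\circ$ is normal. Taking the bracket with a function on $S_f$ gives an equation of smaller degree. So the $a_i$ are Casimir functions.

By (F1), $a_i=b/b'$ with $b,b'\in\C[\cfk]$ coprime. By flatness, $b$ and $b'$ remain coprime in the polynomial ring $\C[S_f]$. So $b'$ does not vanish on $S^\circ$. Then $\psi^*b'$ is a unit on the affine space $\Sigma$, and $b'$ is constant. Thus $F$ is integral over $\C[\cfk]$.

Hence $\psi$ is a connected finite \'etale cover of an affine space, so it is an isomorphism.
\end{proof}

\subsection{Monodromy}

\begin{theorem}\label{thm:obstruction}
Let $f$ be non-principal and let $k\in\C$. Then $\W^k(\g,f)$ decomposes along the principal nilpotent element if and only if either $\g$ is of type $\mathrm A$, or $\g$ is of type $\mathrm B$ and $f$ is subregular.
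\end{theorem}

\begin{proof}
Existence follows from Theorem~\ref{B}(1), Proposition~\ref{prop:moves}(4) and Corollary~\ref{cor:poisson}.

Conversely, suppose that a decomposition exists. Let $X$ be a connected component of $\Spec R_P$. By Lemma~\ref{lem:base}, we obtain a finite \'etale cover $X\times\cfk\to S^\circ$ over $\cfk$.

Choose a dense open subset $\cfk^\circ\subseteq\cfk$, disjoint from the discriminant, over which the pair $(S_f,S^\circ)$ is topologically locally trivial \cite{Ver}. Fix $p\in\cfk^\circ$ and put $\Gamma=\pi_1(\cfk^\circ,p)$. This group surjects onto $\mathsf W$. Let $\mathcal I$ be the finite $\Gamma$-set of irreducible components of codimension one of $S_p\setminus S^\circ_p$. The variety $S_p$ is smooth, so there is a $\Gamma$-equivariant exact sequence
\[ \Hgy^1(S_p^\circ)\longrightarrow\Q^{\mathcal I}\longrightarrow\Hgy^2(S_p)\longrightarrow\Hgy^2(S^\circ_p). \]
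Pull-back along the finite cover $X\to S_p^\circ$ is injective on cohomology. Since the family $X\times\cfk$ is constant, $\Gamma$ acts trivially on the two outer terms.

By (F2) and (F3), $\h_\Q$ is a subrepresentation of $\Hgy^2(S_p)$. It is irreducible and non-trivial, so it maps to zero in $\Hgy^2(S^\circ_p)$. It is therefore a constituent of the semisimple representation $\Q^{\mathcal I}$. So there are an orbit $I\subseteq\mathcal I$ and an equivariant surjection $\Q^I\to\h_\Q$. This surjection maps $I$ onto a non-zero $\mathsf W$-orbit.

On the other hand, the kernel of $\Q^I\to\Hgy^2(S_p)$ consists of invariant vectors, so its dimension is at most $1$. Let $\mu$ be the smallest size of a non-zero $\mathsf W$-orbit in $\h_\Q$, which is the smallest index of a proper parabolic subgroup. We have shown that
\[ \mu\leqslant|I|\leqslant1+\dim\Hgy^2(\mathcal B_f). \]
The following table gives $\mu$ and the upper bound from (F3). In type B, we assume that $f$ is not subregular.
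\[
\begin{array}{c|cccccccc}
 & \mathrm B_{r\geqslant2}&\mathrm C_{r\geqslant3}&\mathrm D_{r\geqslant4}&\mathrm E_6&\mathrm E_7&\mathrm E_8&\mathrm F_4&\mathrm G_2\\\hline
\mu&2r&2r&2r&27&56&240&24&6\\
1+\dim\Hgy^2(\mathcal B_f)\leqslant&r+1&r+2&r+1&7&8&9&7&5
\end{array}
\]
The inequality fails in every column.
\end{proof}

The element $f=0$ is not subregular in type $\mathrm B_r$ for $r\geqslant2$. Together with Theorem~\ref{B}(1), this gives the last assertion of Theorem~\ref{C}.

\end{document}
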